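\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Factor}{\texttt{Factor}}
\newcommand{\Fit}{\texttt{Fit}}
\newcommand{\Cover}{\texttt{Cover}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\clip}{clip}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\err}{err}

\title{Learning NFAs and Context-Free Grammars\\ in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An unknown nondeterministic finite automaton (NFA) with $m$ states labels the words of length $n$, and a learner may ask for the label of any word. For deterministic automata, Angluin's algorithm finds a classifier of error $\varepsilon$ in polynomial time. For NFAs the task is cryptographically hard when test words come from an arbitrary distribution. For the uniform distribution there has been, to our knowledge, neither a hardness result nor a subexponential algorithm.

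We learn NFAs under the uniform distribution in time $(mn/\varepsilon)^{O(\log n)}$. The same bound holds under every distribution generated by a hidden Markov model with at most $m$ states, even if that model is unknown. We also learn arbitrary context-free grammars, ambiguous ones included, in quasi-polynomial time under product distributions.

Our starting point is the mechanism of the approximation schemes for \#NFA: a language is a small union of products at every cut, so one stored sample can serve exponentially many subproblems. A learner cannot see the states that define this union. We replace them by features computed from queries, and fit these features with a loss under which errors grow only by a polynomial factor each time the word length doubles.
\end{abstract}

\section{Introduction}

This paper is about the following learning problem.

\begin{description}
\item[\quad Learn-NFA:] An unknown NFA over $\Sigma=\{0,1\}$ has at most $m$ states. Given $m$, $n$, $\varepsilon$, membership queries to the automaton, and samples from a distribution $\mu$ on $\Sigma^n$, output a classifier that disagrees with the automaton on a set of $\mu$-measure at most $\varepsilon$.
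\end{description}

The basic case is that of uniform $\mu$. The problem arises in several settings.

\paragraph{Model learning.} Query algorithms are used to infer finite-state models of software and protocols~\cite{Vaa}. Their cost is governed by the size of the smallest deterministic model. This can be exponential in the size of a nondeterministic one.

\paragraph{Regular expressions.} An expression of length $m$ has an NFA with $O(m)$ states. Attias, Reyzin, Srebro and Vardi~\cite{ARSV} give conditional hardness results for learning regular expressions without queries under the uniform distribution, and with queries under arbitrary distributions. With queries \emph{and} the uniform distribution, their hardness results need complement or intersection to be added to the syntax. Plain expressions are the remaining case.

\paragraph{Formulas and grammars.} A DNF formula with $t$ terms has an NFA with $O(tn)$ states. Thus Learn-NFA contains the problem solved by Jackson's Harmonic Sieve~\cite{Jac}. It is in turn a special case of learning context-free grammars (CFGs).

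\medskip
Deterministic automata can be learned with queries in polynomial time under every distribution~\cite{Ang}, and so can unambiguous ones~\cite{BBBKV}. For a general NFA this gives time $\poly(2^m,n,1/\varepsilon)$. The guarantee for learning residual automata is likewise stated in terms of the minimal deterministic automaton~\cite{BHKL}. Angluin and Kharitonov~\cite{AK} showed that, under cryptographic assumptions, neither NFAs nor CFGs can be learned with queries in polynomial time under arbitrary distributions. Without queries, even deterministic automata are conditionally hard to learn under the uniform distribution~\cite{DV}. So we need both queries and some restriction on $\mu$. Do the two together remove the exponential cost of nondeterminism?

We show that they do. We solve Learn-NFA in time $(mn/\varepsilon)^{O(\log n)}$ for uniform $\mu$, and more generally for every unknown $\mu$ with a finite-state description of comparable size (Corollary~\ref{cor:nfa}). We learn CFGs of size $m$ under product distributions in time $\exp(O(\log^5(mn/\varepsilon)))$ (Theorem~\ref{thm:cfg}). We know of no earlier subexponential bound for either class. We do not reach polynomial time, and our classifiers are programs rather than automata or grammars.

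\subsection{Overview of our Learner}

Fix an interval $I$ of positions. Split a word into its part $w$ inside $I$ and its \emph{context} $c$ outside $I$. The word is accepted exactly when, for some pair of states $(p,q)$, the part $w$ leads from $p$ to $q$ and $c$ completes an accepting run around it. Hence each of the exponentially many contexts defines a union of the same $m^2$ languages.

This is a two-sided form of the \emph{self-reducible union} property. It was found by Arenas, Croquevielle, Jayaram and Riveros~\cite{ACJR} and named by Meel, Chakraborty and Mathur~\cite{MCM}. Their counting algorithms store samples for polynomially many subproblems and reuse them for every union that comes up later. The speedup in~\cite{MCM} comes from a weaker invariant: the stored samples need not be accurate for all unions at once. We take both ideas from this work.

Our algorithm processes a balanced binary tree of intervals from the leaves to the root. At each interval $I$ it builds two vector-valued maps, $\varphi_I$ on words and $\psi_I$ on contexts, with the following invariants.

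\begin{description}
\item[(Inv-1)] The vector $\varphi_I(w)$ can be computed without queries, from stored samples and the vectors of the two halves of $w$. Computing $\psi_I(c)$ may use queries.
\item[(Inv-2)] For most $w$, the number $\ip{\varphi_I(w)}{\psi_I(c)}$ predicts the label of $(w,c)$ with small loss on average over $c$.
\end{description}

At the root the context is empty, and we obtain a classifier.

The difficulty is the growth of errors. The labels from which $\varphi_I(w)$ is computed are themselves predictions made by the children of $I$. The features that we can find at accuracy $\alpha$ have dimension and norm $\poly(m/\alpha)$. If the sensitivity to wrong labels depended on these quantities, each level would raise the required accuracy to a power, and $\log n$ levels would cost exponential time.

The union property avoids this. The number of pairs $(p,q)$ that witness acceptance is either $0$ or between $1$ and $m^2$. We may therefore insist that a score has the right sign and also has magnitude in $[1,K]$, where $K=2m^2+1$. We charge a score its distance from the prescribed interval. A wrong label changes this charge by at most $2K$, \emph{however large the features are}. Errors then grow by a polynomial factor per level, which is affordable over $\log n$ levels.

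Several other ingredients are known. Paying a polynomial factor at each of logarithmically many levels is how Gore et al.~\cite{GJKSM} sample from a given grammar. Our feature construction is a Frank--Wolfe iteration~\cite{FW}, in the spirit of the matrix decompositions of Frieze and Kannan~\cite{FK}. It predicts one corner of a $2\times2$ submatrix from the other three. Karchmer~\cite{Kar} uses that predictor, with the cut placed between concept and input, to learn randomly drawn concepts. Our use of a loss that is insensitive to wrong labels parallels $L_1$ regression in agnostic learning~\cite{KKMS}.

\paragraph{Organization.} Section~\ref{sec:prelim} fixes notation and defines the losses. Section~\ref{sec:alg} presents two subroutines and the two learners, with their guarantees. The proofs are in Section~\ref{sec:analysis}, and Section~\ref{sec:concl} lists open questions. Three elementary structural lemmas are proved in the appendix.

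\section{Preliminaries}\label{sec:prelim}

\paragraph{Words and contexts.} The target is a function $f:\Sigma^n\to\{-1,1\}$, equal to $1$ on accepted words. We assume $n\ge2$ and $\varepsilon,\delta\in(0,1/2)$. For $I\subseteq[n]$, a context of $I$ is an element of $\Sigma^{[n]\setminus I}$. We write $f(w,c)$ or $f(x,z,c)$ for the label of the word assembled from parts on disjoint positions. The marginal of $\mu$ on $\Sigma^I$ is $\mu_I$. We set $\sgn(0)=1$.

\paragraph{Explicit functions.} A function is \emph{explicit} if the learner holds a program for it that makes no queries. The output classifier must be explicit, and all our time bounds also cover its evaluation. We write $\EE$ for expectation over the randomness of an algorithm, including its samples, and $\E$ for expectation over fresh inputs. Numerical parameters are rational.

\paragraph{Rectangles and certificates.} A \emph{rectangle} in $X\times Z$ is a set $X'\times Z'$ with $X'\subseteq X$ and $Z'\subseteq Z$. A function $N$ has \emph{weight at most $K$} if $N=\sum_j a_j\one_{R_j}$ for rectangles $R_j$ and reals $a_j$ with $\sum_j|a_j|\le K$. In that case $|N|\le K$. We call $f$ \emph{$K$-certified} if for every interval $I$ there is a function $N$ on $\Sigma^I\times\Sigma^{[n]\setminus I}$ of weight at most $K$ with $fN\ge1$ everywhere. This is the dual form of the statement that $f$ has discrepancy at least $1/K$ across each such cut; see~\cite{LS}.

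\begin{lemma}\label{lem:cert}
If $f$ is computed by an NFA with $m$ states, then $f$ is $(2m^2+1)$-certified.
\end{lemma}

A \emph{balanced split} of $S\subseteq[n]$ is a pair $(J,S\setminus J)$, where $J$ is the intersection of $S$ with an interval and $|S|/3\le|J|\le2|S|/3$. There are at most $n^2$ balanced splits. The next lemma is a form of the tree-separator argument of~\cite{LSH}.

\begin{lemma}\label{lem:cover}
Let $f$ be defined by a CFG in Chomsky normal form with $m$ nonterminals. Let $|S|\ge2$ and let $c$ be a context of $S$. Then $\{w\in\Sigma^S:f(w,c)=1\}$ is a union of at most $mn^2$ sets, each a rectangle with respect to some balanced split of $S$.
\end{lemma}

\paragraph{Distributions.} For $C\ge1$, we call $\mu$ \emph{$(C,\gamma)$-decoupled} if for all adjacent intervals $L,R$,
\[
\Pr_{(x,z)\sim\mu_{L\cup R}}\bigl[\mu_{L\cup R}(x,z)>C\,\mu_L(x)\,\mu_R(z)\bigr]\le\gamma .
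\]
Product distributions are $(1,0)$-decoupled. An \emph{$s$-state source} is one of the following:
\begin{itemize}
\item the output distribution of a hidden Markov model with $s$ states, whose transitions may depend on time;
\item the uniform distribution on the words of length $n$ accepted by an $s$-state NFA.
\end{itemize}

\begin{lemma}\label{lem:source}
Every $s$-state source is $(4s^2/\gamma,\gamma)$-decoupled for all $\gamma\in(0,1)$.
\end{lemma}

\subsection{Stable Losses}

A loss $\ell(y,t)$ takes a label $y$ from a subset of $[-1,1]$ and a real score $t$. It is \emph{$K$-stable} if it is convex and $1$-Lipschitz in $t$ and
\[
|\ell(y,t)-\ell(y',t)|\le K|y-y'|\qquad\text{for all }y,y',t .
\]
We use two such losses. Both are piecewise linear in $t$.

The \emph{interval loss}, for $y\in\{-1,1\}$ and $K\ge1$, is
\[
\ell_K(y,t)=\dist(yt,[1,K]).
\]
The intervals $[1,K]$ and $[-K,-1]$ differ by a translation of $K+1\le2K$, so $\ell_K$ is $K$-stable. A certificate $N$ satisfies $\ell_K(f,N)=0$ everywhere. Also,
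\begin{equation}\label{eq:01}
\one[\sgn t\ne y]\le\ell_K(y,t)\le|t|+1 .
\end{equation}

Let $\clip(t)$ be the point of $[0,1]$ nearest to $t$. The \emph{correlation loss}, for $y\in[-1,1]$, is
\[
\ell_*(y,t)=\dist(t,[0,1])-y\clip(t).
\]
Its successive slopes in $t$ are $-1,-y,1$, so it is convex and $1$-Lipschitz. It is $1$-stable because $|\clip(t)|\le1$. It satisfies $\ell_*(y,t)\ge-y\clip(t)$, with equality for $t\in[0,1]$.

\section{A Quasi-Polynomial Learner}\label{sec:alg}

Both learners use two subroutines, \Factor{} and \Fit. These take a loss $\ell$, which is either $\ell_K$, or $\ell_*$ with $K=1$. They also take an accuracy $\alpha\in(0,1]$, and they share the parameters
\begin{equation}\label{eq:par}
a=\frac\alpha5,\quad B=\frac{K^4}{a^3},\quad \lambda=\frac{a^2}{2B^2},\quad
D=\Bigl\lceil\frac{\ln(K/a)}{\lambda}\Bigr\rceil,\quad
T=\Bigl\lceil\frac{4B^4D^2}{\alpha^2}\Bigr\rceil .
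\end{equation}
We put $\Theta=[-B,B]^D$. All of $B,D,T$ are $\poly(K/\alpha)$.

\subsection{Finding Features}

The subroutine \Factor{} has query access to a label matrix $y$ on a finite set $X\times Z$. It can sample from distributions $P_X$ and $P_Z$. It finds column features in which a typical row can be fitted almost as well as by any function of weight $K$.

Let $\bar\ell(y,t)$ be the average of $\ell(y,\cdot)$ over $[t-a,t+a]$. Its derivative in $t$ is $\bar\ell'(y,t)=(\ell(y,t+a)-\ell(y,t-a))/(2a)$.

\begin{algo}[$\Factor(y,P_X,P_Z)$]\label{alg:factor}\leavevmode
\begin{enumerate}
\item Set $N_0=0$. For $t=0,\dots,D-1$:
 \begin{enumerate}
 \item Let $g_t(x,z)$ be $\bar\ell'(y(x,z),N_t(x,z))$, rounded towards zero to a multiple of $a/(2B)$.
 \item Draw $(x_t,z_t)\sim P_X\times P_Z$. Let $M_t(x,z)=-B\,g_t(x,z_t)\,g_t(x_t,z_t)\,g_t(x_t,z)$.
 \item Let $N_{t+1}=(1-\lambda)N_t+\lambda M_t$.
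 \end{enumerate}
\item Return the map $\psi(z)=(g_t(x_t,z))_{0\le t<D}\in[-1,1]^D$.
\end{enumerate}
\end{algo}

The matrices are never written out. The recurrence is closed on the submatrix with rows $x_0,\dots,x_{D-1}$ and columns $z_0,\dots,z_{D-1},z$. So $\psi(z)$ can be computed with $\poly(K/\alpha)$ queries and time. The rounding keeps all bit lengths polynomial.

\begin{theorem}\label{thm:factor}
For every $N$ of weight at most $K$, the output of Algorithm~\ref{alg:factor} satisfies
\[
\EE\,\E_{x}\min_{\theta\in\Theta}\E_{z}\,\ell\bigl(y(x,z),\ip{\theta}{\psi(z)}\bigr)
\le \E_{x,z}\,\ell\bigl(y(x,z),N(x,z)\bigr)+\alpha ,
\]
where $x\sim P_X$ and $z\sim P_Z$ are independent.
\end{theorem}

\subsection{Fitting Subroutine}

The subroutine \Fit{} minimizes the loss on a stored sample. We will give it predicted labels in place of true ones.

\begin{algo}[\Fit]\label{alg:fit}
The input consists of features $\phi_t\in\Theta$, labels $\hat y_t$ and weights $b_t\in\{0,1\}$, for $1\le t\le T$. Weights are $1$ unless specified. Using a fixed deterministic linear programming algorithm, return a minimizer $\hat\theta\in\Theta$ of $\sum_t b_t\,\ell(\hat y_t,\ip{\theta}{\phi_t})$.
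\end{algo}

\begin{theorem}\label{thm:fit}
Let $(\phi,b,y,\hat y)$ be a random tuple in which $\phi\in\Theta$, $b\in\{0,1\}$, and $y,\hat y$ are labels. Put $F(\theta)=\E[b\,\ell(y,\ip\theta\phi)]$. If \Fit{} is given $T$ independent copies of $(\phi,\hat y,b)$, then
\[
\EE\,F(\hat\theta)\le\min_{\theta\in\Theta}F(\theta)+2K\,\E|y-\hat y|+\alpha .
\]
\end{theorem}

The coefficient of the label error does not depend on $B$ or $D$. Also, the bound is on an expectation. We can therefore reuse one stored sample for exponentially many labelings and average the resulting inequalities.

\subsection{Main Algorithm}

Split $[n]$ repeatedly into halves. This gives a binary tree of intervals of depth $h=\lceil\log_2n\rceil$. Each node $I$ receives a distribution $\kappa_I$ on its contexts. The root has only the empty context. If $I$ has children $L$ and $R$, then
\[
\kappa_L=\mu_R\times\kappa_I,\qquad \kappa_R=\mu_L\times\kappa_I .
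\]
A sample from $\kappa_I$ can be assembled from at most $h$ independent samples from $\mu$.

Given $K$, $C$ and $\varepsilon$, set
\[
\gamma=\frac{\varepsilon}{12n},\qquad \rho=\frac{34K^2C}{\gamma},\qquad \eta_d=\frac1{2\rho^{d}}\quad(0\le d\le h).
\]
All calls to the subroutines use the loss $\ell_K$ and the accuracy $\alpha=\eta_h$. The loss of a word $w\in\Sigma^I$ is
\[
e_I(w)=\E_{c\sim\kappa_I}\,\ell_K\bigl(f(w,c),\ip{\varphi_I(w)}{\psi_I(c)}\bigr).
\]
If $I$ has depth $d$, we call $w$ \emph{good} when $e_I(w)\le\eta_d$, and \emph{bad} otherwise.

\begin{algo}[Learning a certified function]\label{alg:main}
At a leaf $I$, let $\varphi_I(0)$ and $\varphi_I(1)$ be the first two unit vectors, and let $\psi_I(c)=(f(0,c),f(1,c),0,\dots,0)$. Process the other nodes from the bottom up. At a node $I$ of depth $d$ with children $L,R$, do the following.
\begin{enumerate}
\item \emph{Screen.} Draw $T\lceil\ln(2^{n+1}/\gamma)\rceil$ contexts from $\kappa_L$. Let $\hat e_L(x)$ be the empirical version of $e_L(x)$ on these contexts. Let $G=\{x\in\Sigma^L:\hat e_L(x)\le2\eta_{d+1}\}$.
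\item \emph{Merge.} Draw $x_1,\dots,x_T\sim\mu_L$. For $z\in\Sigma^R$ and a context $c$ of $I$, define $v(z,c)$ to be the output of \Fit{} on
\[
\text{features }\varphi_L(x_s),\qquad\text{labels }\sgn\ip{\varphi_R(z)}{\psi_R(x_s,c)},\qquad\text{weights }\one_G(x_s).
\]
For $w=(x,z)$, define $p(w,c)=\sgn\ip{\varphi_L(x)}{v(z,c)}$.
\item \emph{Find features.} Let $\psi_I=\Factor(f,\mu_I,\kappa_I)$.
\item \emph{Summarize.} Draw $c_1,\dots,c_T\sim\kappa_I$. Define $\varphi_I(w)$ to be the output of \Fit{} on features $\psi_I(c_t)$ and labels $p(w,c_t)$.
\item \emph{Store.} Using queries, compute and store $\one_G(x_s)$, $\varphi_L(x_s)$, $\psi_R(x_s,c_t)$ and $\psi_I(c_t)$ for all $s,t\le T$.
\end{enumerate}
Finally, store the vector $\psi_{[n]}$ of the empty context. Return the classifier $w\mapsto\sgn\ip{\varphi_{[n]}(w)}{\psi_{[n]}}$.
\end{algo}

Steps 1--4 draw samples and define functions, but they do not tabulate them. Step 1 keeps words of large loss out of the fit in Step 2. As a result, the masses of bad words add up along the tree and are not multiplied.

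\begin{theorem}\label{thm:main}
Suppose that $f$ is $K$-certified and that $\mu$ is $(C,\varepsilon/(12n))$-decoupled. Then Algorithm~\ref{alg:main} runs in time $(KCn/\varepsilon)^{O(\log n)}$. It returns an explicit classifier whose expected error under $\mu$ is at most $\varepsilon/4$.
\end{theorem}

By Markov's inequality, one run has error at most $\varepsilon/2$ with probability at least $1/2$. Make $\lceil\log_2(2/\delta)\rceil$ runs. Estimate all their errors to within $\varepsilon/4$ on fresh samples, with failure probability at most $\delta/2$, and keep the best. Lemmas~\ref{lem:cert} and~\ref{lem:source} then give our main result.

\begin{corollary}\label{cor:nfa}
Given membership queries to an unknown $m$-state NFA and samples from an unknown $s$-state source $\mu$, one can find, with probability at least $1-\delta$, a classifier of error at most $\varepsilon$ under $\mu$. The running time is $(msn/\varepsilon)^{O(\log n)}\poly(\log(1/\delta))$.
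\end{corollary}

The uniform distribution is the case $s=1$.

\subsection{Context-Free Grammars}

For a grammar, different words are witnessed at different cuts, so Theorem~\ref{thm:main} does not apply directly. We instead cover the accepted words greedily, using Lemma~\ref{lem:cover}. Each phase halves a bound on the expected uncovered mass.

Let $\mu$ be a product distribution. Put $k=mn^2$, $\tau=1/(6k)$ and $h'=\lceil\log_{3/2}n\rceil$. For $0\le d\le h'$, put $\varepsilon_d=(\varepsilon/4)\Lambda^{-d}$. Here $\Lambda$ is the least power of two with
\begin{equation}\label{eq:Lambda}
\Lambda\ge5000\,k^4\log_2(1/\varepsilon_{h'})
\end{equation}
and $\Lambda\ge1$. The right side grows only logarithmically in $\Lambda$, so $\Lambda=\poly(mn/\varepsilon)$.

\begin{algo}[$\Cover(S,c,d)$, which learns $f(\cdot,c)$ on $\Sigma^S$]\label{alg:cover}
If $|S|\le1$, query and return the truth table. Otherwise put $\eta=\varepsilon_{d+1}$, $\beta=11\eta$ and $H_0=\emptyset$. Use the subroutines with loss $\ell_*$ and accuracy $\eta$. For $j=0,1,\dots$, as long as $2^{-j}\ge\beta/\tau$, run the following phase with $\zeta=2^j\beta/\tau\le1$.
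\begin{enumerate}
\item For each balanced split $(J,J')$ of $S$, write words as $(x,z)\in\Sigma^J\times\Sigma^{J'}$ and set $V_0=H_j$. For $r=0,\dots,6k-1$:
 \begin{enumerate}
 \item Define
 \[
 g(x,z)=\begin{cases}-1&\text{if }f(x,z,c)=-1,\\ \zeta&\text{if }f(x,z,c)=1\text{ and }(x,z)\notin V_r,\\ 0&\text{otherwise.}\end{cases}
 \]
 Let $\psi=\Factor(g,\mu_J,\mu_{J'})$.
 \item Draw $z_1,\dots,z_T\sim\mu_{J'}$. For each $t$, independently call $\Cover(J,(z_t,c),d+1)$. Define $\hat g_t(x)$ like $g(x,z_t)$, with the returned classifier in place of $f$. Let $u_r(x)$ be the output of \Fit{} on features $\psi(z_t)$ and labels $\hat g_t(x)$.
 \item Draw $x_1,\dots,x_T\sim\mu_J$. Obtain predictions $\check g_t(z)$ of $g(x_t,z)$ in the same way from $\Cover(J',(x_t,c),d+1)$. Let $v_r(z)$ be the output of \Fit{} on features $u_r(x_t)$ and labels $\check g_t(z)$.
 \item Let $V_{r+1}=V_r\cup\{(x,z):\ip{u_r(x)}{v_r(z)}\ge\tau\}$.
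 \end{enumerate}
\item Let $H_{j+1}$ be the union of the sets $V_{6k}$ over all balanced splits.
\end{enumerate}
Return the classifier that accepts exactly the last set $H_j$.
\end{algo}

\begin{theorem}\label{thm:cfg}
Let $f$ be defined by a CFG in Chomsky normal form with $m$ nonterminals, and let $\mu$ be a product distribution. Then $\Cover([n],\emptyset,0)$ runs in time $\exp(O(\log^5(mn/\varepsilon)))$. It returns an explicit classifier of expected error at most $\varepsilon/4$.
\end{theorem}

The confidence is amplified as before. A grammar of size $m$ has a normal form with $O(m)$ nonterminals, so the theorem covers all CFGs.

\section{Technical Analysis}\label{sec:analysis}

For real functions on a probability space, we write $(g,g')=\E[gg']$.

\subsection{Correctness of Algorithm~\ref{alg:factor}}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
The function $\bar\ell$ is convex in the score and satisfies $\ell\le\bar\ell\le\ell+a$. Its derivative lies in $[-1,1]$ and is $(1/a)$-Lipschitz. Hence $|g_t|\le1$, and $|M_t|$, $|N_t|$ and $|N|$ are all at most $B$. Put
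\[
\Delta_t=\E\,\bar\ell(y,N_t)-\E\,\bar\ell(y,N).
\]
Then $\Delta_0\le K$, because $|N|\le K$.

Condition on the first $t$ iterations. Let $A$ be the matrix with entries $\sqrt{P_X(x)P_Z(z)}\,g_t(x,z)$, and let $\sigma$ be its largest singular value. Every rectangle $R$ satisfies $|(g_t,\one_R)|\le\sigma$, so $(g_t,N)\ge-K\sigma$. Averaging over $(x_t,z_t)$ gives
\[
\EE\,(g_t,M_t)=-B\,\E_{x,z,x',z'}\bigl[g_t(x,z)g_t(x,z')g_t(x',z')g_t(x',z)\bigr]
=-B\operatorname{tr}\bigl((AA^{\mathsf T})^2\bigr)\le-B\sigma^4 .
\]
If $\sigma\le a/K$, then $K\sigma\le a$. Otherwise $B\sigma^4\ge K\sigma$. In both cases
\[
\EE\,(g_t,M_t-N)\le K\sigma-B\sigma^4\le a .
\]

Let $g_t^\circ=\bar\ell'(y,N_t)$ be the unrounded derivative. We have $|g_t^\circ-g_t|\le a/(2B)$ and $|M_t-N|\le2B$. Therefore $\EE\,(g_t^\circ,M_t-N)\le2a$. Convexity gives $(g_t^\circ,N-N_t)\le-\Delta_t$. Since $\bar\ell'$ is $(1/a)$-Lipschitz and $|M_t-N_t|\le2B$,
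\[
\EE\,\Delta_{t+1}\le\Delta_t+\lambda\,\EE\,(g_t^\circ,M_t-N_t)+\frac{\lambda^2(2B)^2}{2a}
\le(1-\lambda)\Delta_t+3a\lambda .
\]
Removing the conditioning and iterating, we get $\EE\,\Delta_D\le3a+(1-\lambda)^DK\le4a$. Hence
\[
\EE\,\E\,\ell(y,N_D)\le\E\,\ell(y,N)+5a .
\]
Finally, $N_D(x,z)=\ip{\theta(x)}{\psi(z)}$, where
\[
\theta_t(x)=-\lambda(1-\lambda)^{D-1-t}B\,g_t(x,z_t)\,g_t(x_t,z_t).
\]
Since $\theta(x)\in\Theta$ and $5a=\alpha$, the theorem follows.
\end{proof}

\subsection{Correctness of Algorithm~\ref{alg:fit}}

We use two standard facts~\cite[Chapter 26]{SB}. Let $\xi_1,\dots,\xi_T$ be independent uniform signs.
\begin{itemize}
\item \emph{Symmetrization.} For independent copies $\omega_t$ of a random variable $\omega$ and a bounded family of functions $q_\theta$,
\[
\EE\sup_\theta\Bigl(\E\,q_\theta(\omega)-\frac1T\sum_tq_\theta(\omega_t)\Bigr)\le\frac2T\,\EE\sup_\theta\sum_t\xi_tq_\theta(\omega_t).
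\]
\item \emph{Contraction.} For $1$-Lipschitz maps $\chi_t$ and a bounded set of vectors $s\in\mathbb R^T$,
\[
\EE\sup_s\sum_t\xi_t\chi_t(s_t)\le\EE\sup_s\sum_t\xi_ts_t .
\]
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:fit}]
Let $\hat F(\theta)=\E[b\,\ell(\hat y,\ip\theta\phi)]$, and let $\hat F_T$ be its empirical version. The two facts give
\[
\EE\sup_{\theta\in\Theta}\bigl(\hat F(\theta)-\hat F_T(\theta)\bigr)
\le\frac2T\,\EE\sup_{\theta\in\Theta}\sum_t\xi_t\ip{\theta}{\phi_t}
=\frac{2B}T\sum_{i=1}^D\EE\Bigl|\sum_t\xi_t\phi_{t,i}\Bigr|
\le\frac{2B^2D}{\sqrt T}\le\alpha .
\]
For every fixed $\theta$ we have $\EE\,\hat F_T(\hat\theta)\le\EE\,\hat F_T(\theta)=\hat F(\theta)$. Thus $\EE\,\hat F(\hat\theta)\le\min_\Theta\hat F+\alpha$. Stability gives $|F-\hat F|\le K\,\E|y-\hat y|$ on all of $\Theta$. Applying this on both sides proves the theorem.
\end{proof}

\subsection{Correctness of Algorithm~\ref{alg:main}}

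Fix a node $I$ of depth $d$ with children $L,R$, and put $\eta=\eta_{d+1}\ge\alpha$. In the next three lemmas we condition on everything built at $L$ and $R$.

\begin{lemma}\label{lem:screen}
With probability at least $1-\gamma$, the set $G$ contains every good $x\in\Sigma^L$, and every $x\in G$ has $e_L(x)\le3\eta$.
\end{lemma}

\begin{proof}
We have $\varphi_L(x)\in\Theta$ and $\psi_L(c)\in[-1,1]^D$. By~\eqref{eq:01}, each sampled loss lies in $[0,2BD]$. Let $T'$ be the number of contexts drawn in Step 1. For each $x$, Hoeffding's inequality and~\eqref{eq:par} give
\[
\Pr\bigl[|\hat e_L(x)-e_L(x)|>\eta\bigr]\le2\exp\Bigl(-\frac{T'\eta^2}{2B^2D^2}\Bigr)\le2^{-n}\gamma .
\]
A union bound over $x$ finishes the proof.
\end{proof}

Now also fix a set $G$ with these two properties. Put $\err(w)=\Pr_{c\sim\kappa_I}[p(w,c)\ne f(w,c)]$. Let $W$ be the set of words $w=(x,z)$ such that $x$ and $z$ are good and $\mu_I(w)\le C\mu_L(x)\mu_R(z)$.

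\begin{lemma}\label{lem:merge}
$\EE\,\E_{w\sim\mu_I}[\one_W(w)\err(w)]\le8KC\eta$.
\end{lemma}

\begin{proof}
Fix $z$ and $c$. Apply Theorem~\ref{thm:fit} with $x\sim\mu_L$, feature $\varphi_L(x)$, weight $\one_G(x)$, true label $y=f(x,z,c)$ and predicted label $\hat y=\sgn\ip{\varphi_R(z)}{\psi_R(x,c)}$. Bound the minimum by its value at $\theta=\psi_L(z,c)$. Bound $|y-\hat y|=2\cdot\one[y\ne\hat y]$ using~\eqref{eq:01}. This gives
\begin{align*}
\EE\,\E_x\bigl[\one_G(x)\,\ell_K(y,\ip{\varphi_L(x)}{v(z,c)})\bigr]
\le{}&\E_x\bigl[\one_G(x)\,\ell_K(y,\ip{\varphi_L(x)}{\psi_L(z,c)})\bigr]\\
&+4K\,\E_x\,\ell_K(y,\ip{\varphi_R(z)}{\psi_R(x,c)})+\alpha .
\end{align*}
Multiply by $\one[z\text{ good}]$ and average over $(z,c)\sim\mu_R\times\kappa_I$.

Since $\mu_R\times\kappa_I=\kappa_L$, the first term on the right becomes at most $\E_x[\one_G(x)e_L(x)]\le3\eta$. Since $\mu_L\times\kappa_I=\kappa_R$, the second becomes $4K\,\E_z[\one[z\text{ good}]\,e_R(z)]\le4K\eta$. The right side is therefore at most $3\eta+4K\eta+\alpha\le8K\eta$.

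On the left, use~\eqref{eq:01} and the fact that $G$ contains all good $x$. We obtain
\[
\EE\,\E_{(x,z)\sim\mu_L\times\mu_R}\bigl[\one[x,z\text{ good}]\,\err(x,z)\bigr]\le8K\eta .
\]
On $W$, the measure $\mu_I$ is at most $C$ times $\mu_L\times\mu_R$. The lemma follows.
\end{proof}

\begin{lemma}\label{lem:sum}
$\EE\,\mu_I\{w\in W:w\text{ is bad}\}\le\gamma$.
\end{lemma}

\begin{proof}
Put
\[
e^*(w)=\min_{\theta\in\Theta}\E_{c\sim\kappa_I}\,\ell_K\bigl(f(w,c),\ip\theta{\psi_I(c)}\bigr)\ge0 .
\]
The certificate of $f$ at $I$ has loss zero. So Theorem~\ref{thm:factor} gives $\EE\,\E_{w\sim\mu_I}e^*(w)\le\alpha$.

Condition on Steps 2 and 3, and fix $w$. The contexts in Step 4 are fresh. Theorem~\ref{thm:fit} therefore bounds the conditional expectation of $e_I(w)$ by $e^*(w)+4K\err(w)+\alpha$. Together with Lemma~\ref{lem:merge}, this gives
\[
\EE\,\E_{w\sim\mu_I}[\one_W(w)\,e_I(w)]\le2\alpha+32K^2C\eta\le34K^2C\eta=\gamma\,\eta_d .
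\]
Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\pi_I$ be the probability that $w\sim\mu_I$ is bad, taken over both $w$ and the algorithm. At a leaf the score equals the label, so $\pi_I=0$. At any other node, a bad word $w=(x,z)$ requires one of five events:
\begin{itemize}
\item $x$ is bad;
\item $z$ is bad;
\item $\mu_I(w)>C\mu_L(x)\mu_R(z)$;
\item the conclusion of Lemma~\ref{lem:screen} fails;
\item that conclusion holds and $w$ is a bad word of $W$.
\end{itemize}
Each of the last three has probability at most $\gamma$. Hence $\pi_I\le\pi_L+\pi_R+3\gamma$. The tree has $n-1$ internal nodes, so $\pi_{[n]}\le3n\gamma=\varepsilon/4$. A good word at the root has loss at most $\eta_0=1/2$. By~\eqref{eq:01}, it is classified correctly.

It remains to bound the cost. Given $\varphi_L(x)$, $\varphi_R(z)$ and the stored data, we compute $\varphi_I(x,z)$ by solving $T+1$ linear programs: one for each $v(z,c_t)$, and one in Step 4. No query is needed. So the classifier is explicit, and it solves fewer than $n(T+1)$ linear programs.

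The map $\psi_I$ is computed directly from queries to $f$, without recursion. The program defining $\varphi_I$ involves only values of $\psi_I$ and labels $\pm1$, so bit lengths do not accumulate along the tree. Step 5 makes $\poly(T,n,\log(1/\gamma))$ evaluations of these maps and of $f$. The total time is thus polynomial in $n$ and $K/\alpha$. Since $1/\alpha=2\rho^h$, it is $(KCn/\varepsilon)^{O(\log n)}$.
\end{proof}

\subsection{Correctness of Algorithm~\ref{alg:cover}}

At recursion depth $d$ we have $|S|\le(2/3)^dn$, so only calls with $d<h'$ recurse. We prove by downward induction on $d$ that every call at depth $d$ has expected error at most $\varepsilon_d$ under $\mu_S$, whatever its context. Calls with $|S|\le1$ are exact.

Consider a call with $|S|\ge2$, and assume the claim at depth $d+1$. Let $Y^+$ and $Y^-$ be the sets of words that $f(\cdot,c)$ accepts and rejects.

\begin{lemma}\label{lem:round}
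Condition on the history before round $r$ of some split, and let $Q_r(x,z)=\clip\ip{u_r(x)}{v_r(z)}$. Every rectangle $R$ of that split satisfies
\[
\EE\,(g,Q_r)\ge(g,\one_R)-\beta .
\]
\end{lemma}

\begin{proof}
We have $\mu_S=\mu_J\times\mu_{J'}$. Theorem~\ref{thm:factor} with $N=\one_R$ gives
\[
\EE\,\E_x\min_{\theta\in\Theta}\E_z\,\ell_*(g,\ip\theta{\psi(z)})\le-(g,\one_R)+\eta .
\]
For each $x$, apply Theorem~\ref{thm:fit} to step (b). Here one sample consists of $z_t$ together with the randomness of its recursive call, so the samples are independent and identically distributed. A predicted label differs from the true one only where the recursive classifier errs, and then by at most $2$. Averaged over $x$, the label error is therefore at most $2\eta$. Since $\ell_*$ is $1$-stable, the fit costs at most $4\eta+\eta$. Hence
\[
\EE\,\E\,\ell_*(g,\ip{u_r(x)}{\psi(z)})\le-(g,\one_R)+6\eta .
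\]
For each $z$, apply Theorem~\ref{thm:fit} in the same way to step (c), comparing with $\theta=\psi(z)$. This costs another $5\eta$, so
\[
\EE\,\E\,\ell_*(g,\ip{u_r(x)}{v_r(z)})\le-(g,\one_R)+11\eta .
\]
The left side is at least $-\EE\,(g,Q_r)$.
\end{proof}

\begin{lemma}\label{lem:phase}
Suppose that $\EE\,\mu_S(Y^+\setminus H_j)\le2^{-j}$. Then each round of phase $j$ adds rejected words of expected mass at most $2\beta/\tau^2$. Moreover, $\EE\,\mu_S(Y^+\setminus H_{j+1})\le2^{-j-1}$.
\end{lemma}

\begin{proof}
Fix a split and put $U_r=Y^+\setminus V_r$. These sets decrease with $r$, and $\EE\,\mu_S(U_r)\le2^{-j}$. In round $r$ we have $g=\zeta\one_{U_r}-\one_{Y^-}$. For every rectangle $R\subseteq Y^+$ of this split, Lemma~\ref{lem:round} gives
\begin{equation}\label{eq:round}
\zeta\,\EE\,(\one_{U_r},Q_r)-\EE\,(\one_{Y^-},Q_r)\ge\zeta\,\EE\,\mu_S(U_r\cap R)-\beta .
\end{equation}
Taking $R=\emptyset$ yields $\EE\,(\one_{Y^-},Q_r)\le\zeta2^{-j}+\beta\le2\beta/\tau$. Every word added in the round has $Q_r\ge\tau$. This proves the first assertion.

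Next, drop the term with $Y^-$ from~\eqref{eq:round} and divide by $\zeta$. Since $\beta/\zeta=\tau2^{-j}$,
\[
\EE\,(\one_{U_r},Q_r)\ge\EE\,\mu_S(U_{6k}\cap R)-\tau2^{-j}.
\]
We have $Q_r\le1$ everywhere and $Q_r<\tau$ on $U_{r+1}$. So $(\one_{U_r},Q_r)\le\mu_S(U_r\setminus U_{r+1})+\tau\mu_S(U_r)$, and therefore
\[
\EE\,\mu_S(U_r\setminus U_{r+1})\ge\EE\,\mu_S(U_{6k}\cap R)-2\tau2^{-j}.
\]
The left sides sum to at most $2^{-j}$ over the $6k=1/\tau$ rounds. Thus $\EE\,\mu_S(U_{6k}\cap R)\le3\tau2^{-j}$, and the same bound holds for $R\setminus H_{j+1}$.

By Lemma~\ref{lem:cover}, $Y^+$ is a union of at most $k$ such rectangles, taken over all splits. Summing over them gives $\EE\,\mu_S(Y^+\setminus H_{j+1})\le3k\tau2^{-j}=2^{-j-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cfg}]
The hypothesis of Lemma~\ref{lem:phase} holds for $j=0$, and hence in every phase. There are at most $\log_2(1/\eta)$ phases. Each has at most $k$ splits, with $6k$ rounds per split. At the end, the expected uncovered mass of $Y^+$ is below $\beta/\tau$. The expected error is therefore at most
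\[
\frac\beta\tau+\log_2(1/\eta)\cdot6k^2\cdot\frac{2\beta}{\tau^2}
=66k\eta+4752\,k^4\eta\log_2(1/\eta)\le\Lambda\eta=\varepsilon_d ,
\]
by~\eqref{eq:Lambda}. This completes the induction. At the root, $\varepsilon_0=\varepsilon/4$.

For the cost, put $\mathcal L=\log(mn/\varepsilon)$. Then $\log(1/\varepsilon_{h'})=O(\mathcal L^2)$, so $k,B,D,T$ are all at most $\exp(O(\mathcal L^2))$. In round $r$ we store the features given to \Fit{} and the recursive classifiers. We also store the vectors $v_{r'}(z_t)$ and $u_{r'}(x_t)$ of that round's samples, for all earlier rounds $r'<r$ of the same split and phase.

To test whether $(x,z)\in H_{j+1}$, we test whether it lies in $H_j$, and for each split we compute $u_0(x),v_0(z),u_1(x),v_1(z),\dots$ in order. A label $\hat g_t(x)$ in round $r$ needs:
\begin{itemize}
\item one evaluation of a recursive classifier;
\item one test of whether $(x,z_t)\in H_j$;
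\item the products $\ip{u_{r'}(x)}{v_{r'}(z_t)}$ for $r'<r$, whose factors are already computed or stored.
\end{itemize}
The labels $\check g_t(z)$ are symmetric. No query is needed. Labels lie in $\{-1,0,\zeta\}$, so bit lengths do not accumulate.

A test for $H_{j+1}$ thus costs $\exp(O(\mathcal L^2))$ elementary steps, tests for $H_j$, and evaluations of recursive classifiers. There are $O(\mathcal L^2)$ phases at each of $O(\mathcal L)$ levels of recursion. So the final classifier runs in time $\exp(O(\mathcal L^5))$.

During training, each call makes $\exp(O(\mathcal L^2))$ recursive calls, queries and evaluations of the kind just described. There are $\exp(O(\mathcal L^3))$ calls in all. The training time is therefore also $\exp(O(\mathcal L^5))$.
\end{proof}

\section{Conclusions and Future Work}\label{sec:concl}

With membership queries, NFAs can be learned in quasi-polynomial time under every finite-state source, and CFGs under every product distribution. The union structure that makes approximate counting possible is thus useful even when the states are hidden.

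Whether polynomial time suffices remains open. Our analysis loses a polynomial factor in accuracy at each level of the recursion. For counting, a similar quasi-polynomial bound~\cite{GJKSM} was later made polynomial, first for automata~\cite{ACJR} and then for grammars~\cite{MdC}. It is also open whether an efficient learner can output an automaton of quasi-polynomial size.

\begin{thebibliography}{99}
\bibitem{Ang} D. Angluin. Learning regular sets from queries and counterexamples. \emph{Information and Computation} 75, 1987.
\bibitem{AK} D. Angluin and M. Kharitonov. When won't membership queries help? \emph{Journal of Computer and System Sciences} 50, 1995.
\bibitem{ACJR} M. Arenas, L. A. Croquevielle, R. Jayaram and C. Riveros. \#NFA admits an FPRAS: efficient enumeration, counting, and uniform generation for logspace classes. \emph{Journal of the ACM} 68(6), 2021.
\bibitem{ARSV} I. Attias, L. Reyzin, N. Srebro and G. Vardi. On the hardness of learning regular expressions. arXiv:2510.04834, 2025.
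\bibitem{BBBKV} A. Beimel, F. Bergadano, N. H. Bshouty, E. Kushilevitz and S. Varricchio. Learning functions represented as multiplicity automata. \emph{Journal of the ACM} 47(3), 2000.
\bibitem{BHKL} B. Bollig, P. Habermehl, C. Kern and M. Leucker. Angluin-style learning of NFA. In \emph{IJCAI}, 2009.
\bibitem{DV} A. Daniely and G. Vardi. From local pseudorandom generators to hardness of learning. In \emph{COLT}, 2021.
\bibitem{FW} M. Frank and P. Wolfe. An algorithm for quadratic programming. \emph{Naval Research Logistics Quarterly} 3, 1956.
\bibitem{FK} A. Frieze and R. Kannan. Quick approximation to matrices and applications. \emph{Combinatorica} 19, 1999.
\bibitem{GJKSM} V. Gore, M. Jerrum, S. Kannan, Z. Sweedyk and S. Mahaney. A quasi-polynomial-time algorithm for sampling words from a context-free language. \emph{Information and Computation} 134, 1997.
\bibitem{Jac} J. C. Jackson. An efficient membership-query algorithm for learning DNF with respect to the uniform distribution. \emph{Journal of Computer and System Sciences} 55, 1997.
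\bibitem{KKMS} A. T. Kalai, A. R. Klivans, Y. Mansour and R. A. Servedio. Agnostically learning halfspaces. \emph{SIAM Journal on Computing} 37(6), 2008.
\bibitem{Kar} A. Karchmer. Distributional PAC-learning from Nisan's natural proofs. In \emph{ITCS}, 2024. arXiv:2310.03641.
\bibitem{LSH} P. M. Lewis, R. E. Stearns and J. Hartmanis. Memory bounds for recognition of context-free and context-sensitive languages. In \emph{Switching Circuit Theory and Logical Design}, 1965.
\bibitem{LS} N. Linial and A. Shraibman. Learning complexity vs.\ communication complexity. \emph{Combinatorics, Probability and Computing} 18, 2009.
\bibitem{MCM} K. S. Meel, S. Chakraborty and U. Mathur. A faster FPRAS for \#NFA. \emph{Proceedings of the ACM on Management of Data} 2(2), Article 112, 2024.
\bibitem{MdC} K. S. Meel and A. de Colnet. \#CFG and \#DNNF admit FPRAS. In \emph{SODA}, 2026. arXiv:2406.18224.
\bibitem{SB} S. Shalev-Shwartz and S. Ben-David. \emph{Understanding Machine Learning: From Theory to Algorithms}. Cambridge University Press, 2014.
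\bibitem{Vaa} F. Vaandrager. Model learning. \emph{Communications of the ACM} 60(2), 2017.
\end{thebibliography}

\appendix
\section{Details from Section~\ref{sec:prelim}}

\subsection{Proof of Lemma~\ref{lem:cert}}
Fix an interval $I$. For states $p,q$, let $R_{pq}$ be the set of pairs $(w,c)$ such that:
\begin{itemize}
\item $w$ labels a path from $p$ to $q$;
\item the part of $c$ before $I$ labels a path from an initial state to $p$;
\item the part of $c$ after $I$ labels a path from $q$ to an accepting state.
\end{itemize}
Each $R_{pq}$ is a rectangle, and their union is $f^{-1}(1)$. The function $N=2\sum_{p,q}\one_{R_{pq}}-1$ has weight at most $2m^2+1$. It equals $-1$ on rejected words and is at least $1$ on accepted words. \qed

\subsection{Proof of Lemma~\ref{lem:cover}}
For a nonterminal $A$ and an interval $I$, let $R_{A,I}$ be the set of $w\in\Sigma^S$ such that some parse tree of $(w,c)$ has a node labeled $A$ that spans $I$. This says that $A$ derives the letters in $I$, and that the start symbol derives the remaining letters with $A$ in place of $I$. The first condition depends only on $w$ restricted to $S\cap I$. The second depends only on $w$ restricted to $S\setminus I$. So $R_{A,I}$ is a rectangle of accepted words, and there are at most $mn^2$ such sets.

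Given a parse tree of an accepted word, descend from the root, always moving to a child that spans the most positions of $S$. Stop at the first node that spans at most $2|S|/3$ of them. Such a node exists, because a leaf spans at most $1\le2|S|/3$ positions. Its parent spans more than $2|S|/3$ positions of $S$, so the node itself spans more than $|S|/3$. The word therefore lies in some $R_{A,I}$ whose split is balanced. \qed

\subsection{Proof of Lemma~\ref{lem:source}}
Consider the cut between $L$ and $R$. For each state $j$ we define a measure $\nu_j$ on $\Sigma^n$. For a hidden Markov model, $\nu_j(w)$ is the probability of emitting $w$ and being in state $j$ at the cut. For an NFA, $\nu_j$ is $\mu$ restricted to the words that have an accepting run in state $j$ at the cut.

In both cases $\nu_j$ is a product measure across the cut, and $\nu_j\le\mu\le\sum_i\nu_i$. These properties survive taking marginals on $I=L\cup R$, and from now on $\nu_j$ denotes that marginal. If $\nu_j$ has total mass $p_j>0$, then it equals the product of its two marginals divided by $p_j$. Hence
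\[
\nu_j(x,z)\le\mu_L(x)\mu_R(z)/p_j .
\]

Call $j$ \emph{light} if $p_j<\gamma/(2s)$. The light measures have total mass at most $\gamma/2$. The other measures sum to at most $(2s^2/\gamma)\mu_L(x)\mu_R(z)$ at each point. So wherever $\mu_I(x,z)>(4s^2/\gamma)\mu_L(x)\mu_R(z)$, the light measures sum to at least $\mu_I(x,z)/2$. The set of such points therefore has $\mu_I$-measure at most $\gamma$. \qed

\end{document}
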